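\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}

\title[Hamilton-Jacobi equations with measurable data]{An approximation of controlled empirical measures and the mean field limit of Hamilton-Jacobi equations with measurable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

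\begin{document}

\begin{abstract}
We study viscous Hamilton-Jacobi equations on the set of probability measures on $\R^d$, for Hamiltonians which are neither convex in the momentum nor continuous in the state. We prove a comparison principle for data which are only Lipschitz in total variation. We then determine the rate of convergence of the $N$-particle equations. It is $N^{-1/2}$, in every dimension, for arbitrary bounded measurable pair interactions. When the data also involve statistics which are Lipschitz for the norm dual to a class of functions, one has to add the rate of the law of large numbers for independent Brownian particles in this norm. This is optimal for every class. The proof relies on an approximation of controlled empirical measures by integrable functions, and on a norm built from the Hamiltonian itself.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

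\section{Introduction}
Hamilton-Jacobi (HJ) equations on the set of probability measures describe control problems and zero-sum games involving many particles. Two questions come first: is the solution unique, and how far is it from the value of the problem with $N$ particles? Both call for a smooth penalization of the distance between two measures. Bertucci and Lions \cite{BL} obtain one by regularizing the squared Wasserstein distance, and other works use negative Sobolev norms. In each case the distance is fixed beforehand, and it dictates both the regularity required of the data and the rate one can reach.

We show here that, in the presence of idiosyncratic noise, neither continuity in the state variable nor convexity is needed. The comparison principle holds for Borel Hamiltonians which are Lipschitz in total variation (Theorem \ref{thm:comp}). Our main result, Theorem \ref{thm:main}, is the estimate
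\[
\sup_{t,x}\Big|V^N(t,x)-U\Big(t,\frac1N\sum_{i=1}^N\delta_{x_i}\Big)\Big|\leq C\big(N^{-1/2}+\rho_N(\cF)\big)
\]
between the solution $V^N$ of the $N$-particle equation and the solution $U$ of the limit equation. The data may depend on the measure through any bounded measurable kernel, and through statistics which are Lipschitz for the norm dual to a class of functions $\cF$. The number $\rho_N(\cF)$ is the error made in this norm by $N$ independent Brownian particles, and the estimate is attained when the Hamiltonian vanishes. Thus, whatever $\cF$ is, the worst nonlinear problem converges as fast as the worst linear one.

The proof has two steps. We first replace the empirical measure of controlled particles by an integrable function, with an error which no choice of controls can make larger than for independent particles, up to a constant. We then compare two particle systems in a norm whose unit ball is obtained by iterating the Hamiltonian and the heat semigroup. The point is that this iteration increases the Rademacher complexity only by a bounded factor.

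Section \ref{sec:approx} contains the approximation. The equations, earlier work and the comparison principle are in Section \ref{sec:HJ}, and the convergence is proved in Section \ref{sec:conv}.

\section{Preliminaries}
\subsection{Notation}
The set $\cP$ of Borel probability measures on $\R^d$ is endowed with the weak topology. We write $\la f,z\ra=\int f\,dz$ and $\|z\|_1$ for the total variation of a signed measure $z$, and we identify measures with their densities. For $x\in(\R^d)^N$ we set $m_x=N^{-1}\sum_i\delta_{x_i}$. The heat semigroup is $P_\tau=e^{\tau\Delta}$ and its kernel is $\Gamma_\tau$. Recall that $|\nabla\Gamma_\tau|\leq c_d\tau^{-1/2}\Gamma_{2\tau}$.

We fix $T>0$, $L\geq1$ and an integer $n$. Constants $C$ depend only on $d,n,L$ and an upper bound for $T$. For $b\geq1$ we shall use the weight $\omega(t)=(T-t)^{-1/2}e^{b(T-t)}\geq1$. From $\sqrt{T-t}\leq\sqrt{T-s}+\sqrt{s-t}$ one gets
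\begin{equation}\label{eq:omega}
\int_t^T(s-t)^{-1/2}\omega(s)\,ds\leq 4b^{-1/2}\omega(t).
\end{equation}

\subsection{Complexity of a class of functions}
A \emph{class} is a countable, uniformly bounded set $\cG$ of Borel functions on $\R^d$. We denote by $\overline\cG$ its closure for the uniform norm and set $\|z\|_\cG=\sup_{f\in\cG}|\la f,z\ra|$. With $\xi=(\xi_i)$ independent standard Gaussian vectors, we define
\[
\rho_N(\cG)=\sup_{0<\tau\leq T}\ \sup_{x\in(\R^d)^N}\E\big\|m_{x+\sqrt{2\tau}\xi}-P_\tau m_x\big\|_\cG .
\]
The Rademacher complexity of a class $\cV$ of $\R^k$-valued functions is
\[
R_N(\cV)=\sup_{x\in(\R^d)^N}\E\sup_{v\in\cV}\Big|\frac1N\sum_{i=1}^N\varepsilon_i\cdot v(x_i)\Big|,
\]
where the $\varepsilon_i$ are independent and uniform in $\{-1,1\}^k$. Both quantities are subadditive for sums of classes. They are unchanged if one translates the class, or adds to it opposites or convex combinations of its elements. By symmetrization, $\rho_N\leq2R_N$.

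We shall use Maurer's contraction inequality \cite{Maurer}: if the functions $\psi_i:\R^k\to\R$ are $\ell$-Lipschitz and the $\varepsilon_i'$ are independent signs, then $\E\sup_v\sum_i\varepsilon'_i\psi_i(v(x_i))\leq\sqrt2\,\ell\,\E\sup_v\sum_i\varepsilon_i\cdot v(x_i)$. Applied to $\cV\cup\{0\}$, it shows that for $\psi(x,p)$ Borel and $\ell$-Lipschitz in $p$,
\begin{equation}\label{eq:maurer}
R_N\big(\{\psi(\cdot,v(\cdot)):v\in\cV\}\big)\leq 3\ell R_N(\cV)+N^{-1/2}\sup|\psi(\cdot,0)|.
\end{equation}
No regularity in $x$ is involved here.

\begin{Lemma}\label{lem:dom}
Let $\cG$ be a class and $\tau\in(0,T]$.
\begin{enumerate}
\item[(i)] If $Y_1,\dots,Y_N$ are independent, with laws $\nu_i\leq B\,\Gamma_{2\tau}(\cdot-x_i)$, then
\[
\E\Big\|m_Y-\frac1N\sum_i\nu_i\Big\|_\cG\leq4B\rho_N(\cG).
\]
\item[(ii)] $R_N(\nabla P_\tau\cG)\leq C\tau^{-1/2}\rho_N(\cG)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
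Let $Z'=x+\sqrt{2\tau}\xi$ and $Z=Z'+\sqrt{2\tau}\xi'$, with $\xi'$ an independent copy of $\xi$. Then
\[
S:=m_Z-P_{2\tau}m_x=(m_Z-P_\tau m_{Z'})+P_\tau(m_{Z'}-P_\tau m_x).
\]
As $P_\tau$ is an average of translations, $\E\|S\|_\cG\leq2\rho_N(\cG)$. We can also realize $Z_i$ as $Y_i$ if $\sigma_i=1$ and as some $Y_i'$ if $\sigma_i=0$, where the $\sigma_i$ are Bernoulli variables of parameter $1/B$ and all the variables $Y_i,Y_i',\sigma_i$ are independent. We have $\E\|S-\E[S|\sigma]\|_\cG\leq4\rho_N(\cG)$, and the conditional expectation of $S-\E[S|\sigma]$ given $Y$ is $B^{-1}(m_Y-N^{-1}\sum_i\nu_i)$. This proves (i).

For (ii), write $\partial_kP_\tau f(x_i)=c\tau^{-1/2}\la f,\nu_i^+-\nu_i^-\ra$, with probability measures $\nu_i^\pm\leq C\Gamma_{2\tau}(\cdot-x_i)$. Given independent signs $\varepsilon_i$, draw $Y_i$ according to $\nu_i^{\varepsilon_i}$. The law of $Y_i$ is $\nu_i=(\nu_i^++\nu_i^-)/2$, and $\E[\delta_{Y_i}-\nu_i|\varepsilon]=\varepsilon_i(\nu_i^+-\nu_i^-)/2$. We conclude with (i) and Jensen's inequality, and sum over $k$.
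\end{proof}

\section{The approximation}\label{sec:approx}
A \emph{controlled system} starting from $x\in(\R^d)^N$ is a process
\[
X^i_t=x_i+\int_0^ta^i_r\,dr+\sqrt2\,W^i_t,\qquad |a^i_t|\leq L,\quad 1\leq i\leq N,
\]
where the $W^i$ are independent Brownian motions in some filtration and the $a^i$ are progressively measurable. Each drift may depend on the past of all the particles. We set $m_t=m_{X_t}$ and, for $t\in(0,T]$,
\[
u^i_t=\Gamma_t(\cdot-x_i)-\int_0^ta^i_r\cdot\nabla\Gamma_{t-r}(\cdot-X^i_r)\,dr,\qquad u_t=\frac1N\sum_iu^i_t,\qquad\zeta_t=m_t-u_t.
\]
The function $u_t\in L^1(\R^d)$, which may change sign, is our approximation of $m_t$. The error $\zeta_t$ is the stochastic convolution in the mild equation for $m_t$. This classical splitting is used for empirical measures by Bechtold and Coppini \cite{BC}, and a similar martingale term is isolated by Munoz \cite{Munoz} in mean field control.

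\subsection{Basic properties}
Clearly
\begin{equation}\label{eq:uL1}
\|u_t-P_tm_0\|_1\leq C\sqrt t .
\end{equation}
We also need slightly better integrability. Let $q=2d/(2d-1)$ and let $e_t$ be the probability density proportional to $e^{-|y|/\sqrt t}$.

\begin{Lemma}\label{lem:Lq}
There is a constant $A$, depending on $d,L,T$, such that for every controlled system, every $t\in(0,T]$ and every probability density $\gamma\geq\frac12e_t*m_0$, we have $\|u_t/\gamma\|_{L^q(\gamma)}\leq A$ with probability at least $1-1/N$.
\end{Lemma}
\begin{proof}
Let $\|w\|_{(i)}^q=\int|w|^qe_t(\cdot-x_i)^{1-q}$. Bounding $\Gamma_{2\tau}^{q-1}$ by its maximum, we find for $\tau\leq t$
\[
\|\Gamma_{2\tau}(\cdot-y)\|_{(i)}\leq C(t/\tau)^{1/4}e^{|y-x_i|/\sqrt t}.
\]
As $\tau^{-3/4}$ is integrable, $\|u^i_t\|_{(i)}\leq\Theta_i:=C\exp(\sqrt{2/t}\,\sup_{r\leq t}|W^i_r|)$. The $\Theta_i$ are independent, with a common law which does not depend on $t$ and has all its moments. The convexity of $(w,\gamma)\mapsto|w|^q\gamma^{1-q}$ gives $\int|u_t|^q\gamma^{1-q}\leq2^{q-1}N^{-1}\sum_i\Theta_i^q$, and Chebyshev's inequality concludes.
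\end{proof}

The error will be estimated with the help of a heat kernel with slightly heavier tails.

\begin{Lemma}\label{lem:Q}
Let $Q_\tau(y)=Z_\tau^{-1}\Gamma_\tau(y)\exp(L\sqrt{\tau+|y|^2})$, normalized to be a probability density, and let $\Xi_\tau=(\partial_\tau-\Delta)Q_\tau$. Then $\|Q_\tau-\Gamma_\tau\|_1\to0$ as $\tau\to0$, and for $\tau\leq T$,
\[
Q_\tau\leq C\Gamma_{2\tau},\qquad-\Xi_\tau+L|\nabla Q_\tau|\leq C\tau^{-1/2}Q_\tau,\qquad\|\Xi_\tau\|_1+\|\nabla Q_\tau\|_1\leq C\tau^{-1/2}.
\]
\end{Lemma}
\begin{proof}
The convergence and the first bound are immediate. With $\varrho=\sqrt{\tau+|y|^2}$, we have $|\nabla\varrho|\leq1$ and $|\partial_\tau\varrho|+|\Delta\varrho|+|\partial_\tau\log Z_\tau|\leq C\tau^{-1/2}$. Hence
\[
\Big|\frac{\Xi_\tau}{Q_\tau}-\frac{L|y|^2}{\tau\varrho}\Big|\leq\frac C{\sqrt\tau},\qquad\frac{|\nabla Q_\tau|}{Q_\tau}\leq\frac{|y|}{2\tau}+L.
\]
It remains to observe that $|y|-\sqrt\tau\leq|y|^2/\varrho\leq|y|$.
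\end{proof}

Fix $s\in(0,T]$. For $t<s$ we set $Q^i_t=Q_{s-t}(\cdot-X^i_t)$. By It\^o's formula, $dQ^i_t(y)$ is the sum of a stochastic differential in $W^i$ and of a drift, which we write $\eta^i_t(y)Q^i_t(y)\,dt$. Lemma \ref{lem:Q} gives
\begin{equation}\label{eq:eta}
\eta^i_t\leq b_t:=C(s-t)^{-1/2},\qquad\int\eta^i_tQ^i_t\,dy=0.
\end{equation}

\subsection{Size of the error}
The next result says that controls cannot amplify the fluctuations of independent particles, in any norm. The potential in its proof, in which the future of the particles is simulated, is in the spirit of the random playout of \cite{RSS}.

\begin{Prop}\label{prop:zeta}
For every controlled system, every class $\cG$ and every $s\in(0,T]$,
\[
\E\|\zeta_s\|_\cG\leq C\rho_N(\cG).
\]
\end{Prop}
\begin{proof}
By monotone convergence we may assume that $\cG=\{f_1,\dots,f_k\}$ is finite and symmetric. Let $f=(f_1,\dots,f_k)$, and let $S(w)=\beta^{-1}\log\sum_le^{\beta w_l}$ for $w\in\R^k$. This function is convex and its gradient is a probability vector. Set
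\[
\Theta_t=\frac1N\sum_i\Big(\la f,Q^i_0\ra+\int_0^t\la f,\eta^i_rQ^i_r\ra\,dr\Big),\qquad\Sigma=\frac1N\sum_if(Y_i)-\Theta_t,\qquad\Phi_t=\tilde\E\,S(\Sigma),
\]
where $\tilde\E$ integrates only over independent variables $Y_i$ of laws $Q^i_t$. For $t<s$, $\Phi_t$ is a smooth function of $(t,X_t,\Theta_t)$, and its drift is $\sum_iD_i$ with
\[
D_i=\tilde\E[\eta^i_t(Y_i)S(\Sigma)]-\frac1N\tilde\E[\nabla S(\Sigma)]\cdot\la f,\eta^i_tQ^i_t\ra.
\]
By \eqref{eq:eta}, $\nu_i=(1-\eta^i_t/b_t)Q^i_t$ is a probability measure, and $\eta^i_tQ^i_t=b_t(Q^i_t-\nu_i)$. Jensen's inequality for $\nu_i$, followed by the convexity of $S$, yields
\begin{align*}
\tilde\E[\eta^i_t(Y_i)S(\Sigma)]&\leq b_t\,\tilde\E\Big[S(\Sigma)-S\Big(\Sigma-\frac{f(Y_i)-\la f,\nu_i\ra}N\Big)\Big]\\
&\leq\frac{b_t}N\,\tilde\E\big[\nabla S(\Sigma)\cdot(f(Y_i)-\la f,\nu_i\ra)\big].
\end{align*}
Therefore $D_i\leq b_tN^{-1}\tilde\E[\nabla S(\Sigma)\cdot(f(Y_i)-\la f,Q^i_t\ra)]$, and by Lemma \ref{lem:dom}(i),
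\[
\sum_iD_i\leq b_t\,\tilde\E\Big\|m_Y-\frac1N\sum_iQ^i_t\Big\|_\cG\leq Cb_t\rho_N(\cG).
\]
In the same way $\Phi_0\leq C\rho_N(\cG)+\beta^{-1}\log k$. We integrate in time, use $\Phi_t\geq S(\tilde\E\Sigma)$ and let $\beta\to\infty$ to obtain
\[
\E\max_l\Big(\frac1N\sum_i\la f_l,Q^i_t\ra-\Theta^l_t\Big)\leq C\rho_N(\cG).
\]

Now let $t\to s$. We have $P_{s-t}f(X^i_t)\to f(X^i_s)$ almost surely: without drift this is martingale convergence, and the general case follows from Girsanov's theorem. Hence $\la f,Q^i_t\ra\to f(X^i_s)$. Moreover
\[
\la f,\eta^i_tQ^i_t\ra=\big(a^i_t\cdot\nabla Q_{s-t}*f-\Xi_{s-t}*f\big)(X^i_t).
\]
Inserting Duhamel's formula $Q_\tau=\Gamma_\tau+\int_0^\tau\Gamma_{\tau-r}*\Xi_r\,dr$ in $\Theta_s$, we find
\[
\la f,m_s\ra-\Theta_s=\la f,\zeta_s\ra+\int_0^s\la\Xi_r*f,\zeta_{s-r}\ra\,dr.
\]
Denoting by $\cG_y$ the translate of $\cG$ by $y$, we have thus proved
\[
\E\|\zeta_s\|_\cG\leq C\rho_N(\cG)+\int_0^s\!\!\int_{\R^d}|\Xi_r(y)|\,\E\|\zeta_{s-r}\|_{\cG_y}\,dy\,dr.
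\]
This applies to every $s$ and every translate of $\cG$. Hence the finite number $\alpha=\sup_{s,y}e^{-bs}\E\|\zeta_s\|_{\cG_y}$ satisfies $\alpha\leq C\rho_N(\cG)+Cb^{-1/2}\alpha$, and we take $b$ large.
\end{proof}

For a kernel $K$ we write $Kz(x)=\int K(x,y)z(dy)$. If $K$ is merely measurable, the functions $K(x,\cdot)$ need not satisfy any uniform law of large numbers. The following averaged estimate replaces it.

\begin{Prop}\label{prop:K}
If $K:\R^d\times\R^d\to\R^n$ is Borel and $|K|\leq1$, then for every controlled system and every $s\in(0,T]$,
\[
\E\la|K\zeta_s|,m_s\ra\leq CN^{-1/2}.
\]
\end{Prop}
\begin{proof}
We may take $n=1$. Let $\zeta^l_t=\delta_{X^l_t}-u^l_t$, so that $\|\zeta^l_t\|_1\leq C_1$ for a constant $C_1$. It is enough to prove that, for each $i$,
\begin{equation}\label{eq:K2}
\E\Big|\sum_{l\neq i}K\zeta^l_s(X^i_s)\Big|^2\leq CN.
\end{equation}
This inequality is stable under pointwise limits of kernels bounded by $1$, so we may assume that $K$ is continuous. For fixed $y$, the process $M^l_t(y)=\la K(y,\cdot),P_{s-t}\zeta^l_t\ra$ is a stochastic integral with respect to $W^l$, bounded by $C_1$. Hence
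\[
Y_t(y)=C_1^2N+\sum_{k\neq l,\ k,l\neq i}M^k_t(y)M^l_t(y)\ \geq\ \Big|\sum_{l\neq i}M^l_t(y)\Big|^2
\]
is a nonnegative martingale, orthogonal to $W^i$. By \eqref{eq:eta}, $\exp(-\int_0^tb_r\,dr)\,Q^i_t(y)Y_t(y)$ is a supermartingale on $[0,s)$. Integrating in $y$ we get
\[
\E\int Q^i_t(y)\Big|\sum_{l\neq i}M^l_t(y)\Big|^2dy\leq CN.
\]
As $t\to s$, $Q^i_t\to\delta_{X^i_s}$ weakly and $M^l_t\to K\zeta^l_s$ locally uniformly, which gives \eqref{eq:K2}.
\end{proof}

\section{Hamilton-Jacobi equations with measurable data}\label{sec:HJ}
\subsection{Setting}
The equation under study is
\begin{equation}\label{hj}
-\partial_tU-\int_{\R^d}\operatorname{div}_x(D_\mu U)\,d\mu+\int_{\R^d}H(x,D_\mu U(t,\mu,x),\mu)\,\mu(dx)=0\ \text{ in }(0,T)\times\cP,
\end{equation}
with terminal condition $G:\cP\to\R$. Its $N$-particle version is
\begin{equation}\label{hjN}
-\partial_tV^N-\sum_{i=1}^N\Delta_{x_i}V^N+\frac1N\sum_{i=1}^NH(x_i,ND_{x_i}V^N,m_x)=0,\qquad V^N(T,x)=G(m_x).
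\end{equation}

Comparison principles for \eqref{hj} and its variants are proved in \cite{DS,BL,BL2} with the Wasserstein distance, and in \cite{SY,DJS,BEHZ} with weaker Hilbertian norms. As far as we know, the available proofs all rely on the continuity of the data in $x$, usually Lipschitz. For non convex $H$ with data Lipschitz in $x$ and for the distance $W_1$, Daudin, Jackson and Seeger \cite{DJS} prove that $V^N$ converges, without a rate. Non optimal rates for smooth data are obtained by viscosity methods in \cite{BEZ}, and \cite{DJS2} gives rates in the absence of idiosyncratic noise. For convex $H$, an algebraic rate was found in \cite{CDJS}. Daudin, Delarue and Jackson \cite{DDJ} reached $N^{-1/2}$ for data which are regular in a sufficiently negative Sobolev space, and the closest result to ours is that of Munoz \cite{Munoz}, who obtained the optimal rate on the torus for smooth uniformly convex $H$ and $W_1$-Lipschitz costs. Quantitative mean field limits for bounded measurable kernels are known for particles without control, see Jabin and Wang \cite{JW} and Lacker \cite{Lacker}.

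Several of these works allow for a common noise, which we do not treat. The non degeneracy of the idiosyncratic noise is essential in all that follows.

\subsection{Definition of viscosity solutions}
Since $H$ is only measurable in $x$, the equation has to be tested at absolutely continuous measures. Following \cite{FK,DS,BL}, we enforce this with an entropy. Let $\gamma_*$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, and set
\[
E(\mu)=\int\log\frac{\mu}{\gamma_*}\,d\mu\geq0,\qquad\cI(\mu)=4\int|\nabla\sqrt\mu|^2dx,
\]
with the value $+\infty$ when these are not defined. Both functions are lower semi-continuous, and the sublevel sets of $E$ are compact.

A \emph{test function} is a continuous $\Phi:(0,T)\times\cP\to\R$ such that $\partial_t\Phi$ is continuous and such that, for some continuous map $\varphi:(0,T)\times\cP\to C^2_b(\R^d)$,
\[
\Phi(t,\nu)-\Phi(t,\mu)=\int_0^1\la\varphi(t,\mu+\theta(\nu-\mu)),\nu-\mu\ra\,d\theta.
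\]
Then $D_\mu\Phi=\nabla\varphi$, and the left side of \eqref{hj} for $\Phi$ is
\[
\mathcal H[\Phi](t,\mu)=-\partial_t\Phi+\la H(\cdot,\nabla\varphi,\mu)-\Delta\varphi,\mu\ra.
\]

\begin{Def}\label{def:visc}
A bounded upper semi-continuous $U:(0,T)\times\cP\to\R$ is a viscosity sub-solution of \eqref{hj} if
\[
\limsup_{t\to T}\ \sup_{\mu\in\cP}\big(U(t,\mu)-G(P_{T-t}\mu)\big)\leq0
\]
and if there is a constant $c_0$ with the following property. For every $\kappa\in(0,1)$, every test function $\Phi$ and every point of local maximum $(t,\mu)$ of $U-\Phi-\kappa E$, we have $\cI(\mu)<\infty$ and
\[
\mathcal H[\Phi](t,\mu)+\frac\kappa2\cI(\mu)\leq c_0\kappa.
\]
Super-solutions are defined symmetrically, with $\mathcal H[\Phi]-\frac\kappa2\cI\geq-c_0\kappa$ at the points of local minimum of $U-\Phi+\kappa E$. A solution is both a sub and a super-solution.
\end{Def}

When $H$ is Lipschitz in $p$, this inequality is what remains of the one in \cite{BL}, where $\Phi+\kappa E$ is inserted in the equation, after an integration by parts and Young's inequality. The terminal condition is the usual one if $G$ is uniformly continuous for $W_1$. It is written in this way because $G$ need not be weakly continuous.

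\subsection{Comparison principle}
The penalization below follows the heat semigroup, in the spirit of Tataru's distance \cite{Tataru}. It is a simple model for the one of Section \ref{sec:conv}.

\begin{Theorem}\label{thm:comp}
Assume that $H$ is Borel, that $|H(x,p,\mu)|\leq L(1+|p|)$ and that
\[
|H(x,p,\mu)-H(x,p,\nu)|\leq L(1+|p|)\|\mu-\nu\|_1,\qquad|G(\mu)-G(\nu)|\leq L\|\mu-\nu\|_1.
\]
If $U$ is a sub-solution and $V$ a super-solution, then $U(t,\mu)\leq V(t,\mu)$ whenever $E(\mu)<\infty$. In particular, \eqref{hj} has at most one viscosity solution.
\end{Theorem}
\begin{proof}
For $\eta\in(0,1)$ and $z=\mu-\nu$, let
\[
S(z)=\int\Big(\sqrt{\eta^2+(P_\eta z)^2}-\eta\Big)dx,\qquad\Psi(t,z)=LS(P_{T-t}z)+B\int_t^T\omega(s)S(P_{s-t}z)\,ds.
\]
The derivative of $S$ is $P_\eta$ applied to a function bounded by $1$. Hence $\Psi\geq0$ is a test function in $(t,\mu)$ and in $(t,\nu)$, and by \eqref{eq:omega} its derivative $\varphi$ with respect to $z$ satisfies
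\[
\partial_t\Psi+\la\Delta\varphi,z\ra=-B\omega(t)S(z),\qquad|\nabla\varphi|\leq c_d(L+4Bb^{-1/2})\omega(t).
\]
We choose $B=2L(1+2c_dL)$, and then $b$ such that $4Bb^{-1/2}\leq L$. This gives
\begin{equation}\label{eq:Hdiff}
|\la H(\cdot,\nabla\varphi,\mu),\mu\ra-\la H(\cdot,\nabla\varphi,\nu),\nu\ra|\leq2L(1+\|\nabla\varphi\|_\infty)\|z\|_1\leq B\omega(t)\|z\|_1.
\end{equation}

Suppose that $U(t_0,\mu_0)-V(t_0,\mu_0)=2\theta>0$ with $E(\mu_0)<\infty$. Fix $\delta$, and then $\kappa$, such that $2\delta/t_0+2\kappa E(\mu_0)\leq\theta$ and $2c_0\kappa\leq\delta/T^2$, where $c_0$ is valid for both $U$ and $V$. Fix $T'\in(t_0,T)$ such that, for all $\mu$ and $\nu$,
\begin{equation}\label{eq:Tprime}
U(T',\mu)-V(T',\nu)\leq\theta/2+L\|P_{T-T'}(\mu-\nu)\|_1.
\end{equation}
The function
\[
U(t,\mu)-V(s,\nu)-\Psi(t,\mu-\nu)-\kappa(E(\mu)+E(\nu))-\frac{(t-s)^2}\eps-\frac\delta t-\frac\delta s
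\]
reaches its maximum over $(0,T']^2\times\cP^2$ at some $(t,s,\mu,\nu)$, and this maximum is at least $\theta$. The measures $\mu,\nu$ lie in a sublevel set of $E$ which depends neither on $\eta$ nor on $\eps$. This set is tight, so, uniformly on it and for $r\in[0,T]$,
\begin{equation}\label{eq:S}
\|P_{\eta+r}z\|_1-S(P_rz)\leq\int\min(\eta,|P_{\eta+r}z|)\,dx=o(1)\quad\text{as }\eta\to0.
\end{equation}

If $t,s<T'$, we subtract the two viscosity inequalities and use \eqref{eq:Hdiff}:
\[
\frac{\delta}{T^2}+\frac\kappa2(\cI(\mu)+\cI(\nu))\leq B\omega(t)\big(\|z\|_1-S(z)\big).
\]
We have $\|\mu-P_\eta\mu\|_1\leq C\sqrt\eta\,\|\nabla\mu\|_1\leq C\sqrt{\eta\,\cI(\mu)}$, and the same for $\nu$. As $\omega$ is bounded on $(0,T']$, Young's inequality and \eqref{eq:S} give $\delta/T^2\leq o(1)$. This is false for $\eta$ small, independently of $\eps$.

For such $\eta$ we thus have $\max(t,s)=T'$ for every $\eps$. Let $\eps\to0$ along a sequence for which $\mu$ and $\nu$ converge. Semi-continuity and \eqref{eq:Tprime} give, at the limit,
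\[
\theta/2\leq L\big(\|P_{T-T'}z\|_1-S(P_{T-T'}z)\big)\leq\frac{C\eta}{T-T'}+o(1),
\]
which is again false for $\eta$ small. Uniqueness follows since solutions are continuous and $\{E<\infty\}$ is dense.
\end{proof}

\section{Convergence of the particle systems}\label{sec:conv}
\subsection{Assumptions and main result}
From now on, the data are of the form
\[
H(x,p,\mu)=h(x,p,J(x,\mu)),\quad G(\mu)=\int g(x,J(x,\mu))\,\mu(dx),\quad J(x,\mu)=K\mu(x)+F(\mu)\in\R^n.
\]
We fix a class $\cF$ of functions bounded by $1$. We assume that $h,g,K,F$ are Borel and that
\begin{equation}\label{hyp}
\begin{gathered}
|h(x,0,j)|\leq L,\qquad|h(x,p,j)-h(x,p',j')|\leq L|p-p'|+L(1+|p|)|j-j'|,\\
|g(x,j)|\leq L,\qquad|g(x,j)-g(x,j')|\leq L|j-j'|,\\
|K|\leq1,\qquad|F|\leq1,\qquad|F(\mu)-F(\nu)|\leq\|\mu-\nu\|_\cF .
\end{gathered}
\end{equation}
Theorem \ref{thm:comp} applies, with $3L$ in place of $L$. A typical example is the Isaacs Hamiltonian $h=\sup_\alpha\inf_\beta\{-b_{\alpha\beta}(x,j)\cdot p-f_{\alpha\beta}(x,j)\}$, with countably many actions and with drifts and costs which are Borel, uniformly bounded and uniformly Lipschitz in $j$. We set
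\[
r_N=N^{-1/2}+\rho_N(\cF).
\]

By Picard iteration in Duhamel's formula and \eqref{eq:omega}, the equation \eqref{hjN} has a unique mild solution $V^N$ such that $(T-t)^{1/2}DV^N$ is bounded. Along a controlled system starting from $x$, for $t+\tau\leq T$,
\begin{equation}\label{eq:ito}
\E V^N(t+\tau,X_\tau)-V^N(t,x)=\E\int_0^\tau\frac1N\sum_i\big(H(X^i_s,p^i_s,m_s)+a^i_s\cdot p^i_s\big)ds,
\end{equation}
where $p^i_s=ND_{x_i}V^N(t+s,X_s)$. Indeed, without drift, It\^o's formula for $V^N$ follows from Duhamel's formula, and one then applies Girsanov's theorem.

\begin{Theorem}\label{thm:main}
Assume \eqref{hyp} and $\rho_N(\cF)\to0$. Then \eqref{hj} has a unique viscosity solution $U$. It extends continuously to $t=0$, and for all $N\geq1$,
\begin{equation}\label{eq:main}
\sup_{0\leq t<T}\ \sup_{x\in(\R^d)^N}|V^N(t,x)-U(t,m_x)|\leq C\,r_N,
\end{equation}
where $C$ depends only on $d,n,L,T$. Conversely, for every class $\cF$ and every $N$, there are data satisfying \eqref{hyp}, with $h=0$, for which the left side of \eqref{eq:main} is at least $r_N/8$.
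\end{Theorem}

\begin{Rem}\label{rem:ex}
Classical bounds on empirical processes \cite{vdVW} give the following cases.
\begin{enumerate}
\item If $F=0$, the rate is $N^{-1/2}$ in every dimension, for any bounded measurable $K$. This includes interactions through ranks or through indicator functions of neighborhoods.
\item The rate is also $N^{-1/2}$ if $\cF$ is a Vapnik-Chervonenkis class of sets, for instance if $F$ is Lipschitz for the Kolmogorov distance.
\item If $\cF$ is a bounded set of periodic $C^s$ functions, the rate is $N^{-s/d}$ for $s<d/2$ and $N^{-1/2}$ for $s>d/2$. For $W_1$ on the torus it is $N^{-1/d}$ if $d\geq3$, and $\sqrt{\log N/N}$ if $d=2$, see \cite{BobL}.
\end{enumerate}
Optimality is meant over all data satisfying \eqref{hyp}. Particular Hamiltonians can do better, as \cite{Munoz} shows in dimension one.
\end{Rem}

The idea that a complexity of this kind governs mean field approximations appears for Gibbs measures in the works of Eldan \cite{Eldan} and Augeri \cite{Augeri}, and for McKean-Vlasov dynamics in that of Han, Hu and Long \cite{HHL}.

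Theorem \ref{thm:main} will follow from a direct comparison between two particle systems. Let
\[
D_\tau(z)=\|P_\tau z\|_1+\int_0^\tau(\tau-s)^{-1/2}\|P_sz\|_1\,ds.
\]

\begin{Prop}\label{prop:NM}
Under \eqref{hyp}, for all $t<T$, $x\in(\R^d)^N$ and $y\in(\R^d)^M$,
\[
|V^N(t,x)-V^M(t,y)|\leq C(r_N+r_M)+CD_{T-t}(m_x-m_y).
\]
\end{Prop}

The next two subsections are devoted to its proof. The equation is autonomous and $\rho_N$ is nondecreasing in $T$, so we may assume $t=0$. We fix $x$ and $y$.

\subsection{A norm built from the Hamiltonian}
A \emph{family} $\cA$ is a countable set of Borel functions of time and space, and $\cA_t$ denotes the class of their values at time $t$.

Let $\gamma_t=\frac12e_t*(m_x+m_y)$. Take a countable symmetric subset of $C_c(\R^d)$ which contains $0$ and is dense in $L^q$ of every probability measure, and retract it radially, for each $t$, onto the ball of radius $2A$ of $L^q(\gamma_t)$. We obtain a family $\Theta$ such that $\Theta_t$ is dense in this ball. Let $\Theta'$ be its $\R^n$-valued analogue. We define two families by
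\begin{align*}
\cK_t&=\{K(\theta\gamma_t)+c\ :\ \theta\in\Theta_t,\ c\in\mathbb Q^n,\ |c|\leq1\},\\
\cB_t&=\Big\{f+\int K(w,\cdot)\cdot\theta(w)\gamma_t(w)\,dw\ :\ f\in\cF\cup(-\cF)\cup\{0\},\ \theta\in\Theta'_t\Big\}.
\end{align*}
Their elements are bounded by $1+2A$. The exponent conjugate to $q$ is $2d$, so
\[
\|z\|_{\cB_t}=\|z\|_\cF+2A\|Kz\|_{L^{2d}(\gamma_t)}.
\]
By Khintchine's inequality, $\E\|k^{-1}\sum_{i\leq k}\varepsilon_i\cdot K(w_i,\cdot)\|_{L^{2d}(\gamma_t)}\leq Ck^{-1/2}$ for any points $w_i$, and similarly with the two variables of $K$ exchanged. Hence, for every integer $k$,
\begin{equation}\label{eq:KB}
R_k(\cK_t)\leq Ck^{-1/2},\qquad\rho_k(\cB_t)\leq Cr_k.
\end{equation}
These families take care of the dependence of the data on the measure.

\begin{Lemma}\label{lem:freeze}
Consider controlled systems starting from $x$ and from $y$, with associated processes $(m,u,\zeta)$ and $(m',u',\zeta')$, and let $z=u-u'$. There are a process $Z_t\geq0$ with $\E Z_t\leq C(r_N+r_M)$ and a random $\chi_t\in\overline{\cK_t}$ such that, for every Borel $\psi(w,j)$ bounded by $\ell$ and $\ell$-Lipschitz in $j$,
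\begin{multline*}
|\la\psi(\cdot,J(\cdot,m_t)),m_t\ra-\la\psi(\cdot,J(\cdot,m'_t)),m'_t\ra|\\
\leq|\la\psi(\cdot,\chi_t),m_t-m'_t\ra|+\ell\|z_t\|_{\cB_t}+\ell Z_t.
\end{multline*}
\end{Lemma}
\begin{proof}
We omit the index $t$. If the bound of Lemma \ref{lem:Lq} fails for $u$ or $u'$, we take $\chi=0$ and $Z=2$. Otherwise $\chi:=Ku'+F(m')$ and $Kz$ both belong to $\overline\cK$, and
\[
J(\cdot,m')-\chi=K\zeta',\qquad J(\cdot,m)-\chi=K\zeta+Kz+F(m)-F(m').
\]
We have $|F(m)-F(m')|\leq\|z\|_\cF+\|\zeta\|_\cF+\|\zeta'\|_\cF$. Writing $m=u+\zeta$ and using H\"older's inequality,
\[
\la|Kz|,m\ra\leq A\|Kz\|_{L^{2d}(\gamma)}+\|\zeta\|_{|\cK|},
\]
where $|\cK|$ is the class of the moduli of the elements of $\cK$. The inequality thus holds with
\[
Z=\la|K\zeta|,m\ra+\la|K\zeta'|,m'\ra+\|\zeta\|_{|\cK|}+\|\zeta\|_\cF+\|\zeta'\|_\cF.
\]
The bound on $\E Z$ follows from Propositions \ref{prop:zeta} and \ref{prop:K}, together with \eqref{eq:maurer} and \eqref{eq:KB}.
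\end{proof}

We now build a family which contains the Hamiltonian evaluated at all the gradients that the family itself generates. Let $\lambda$ be the measure $ds+\delta_T$ on $(0,T]$.

\begin{Lemma}\label{lem:family}
There are a function $\ell$ on $(0,T]$, with $\ell(T)=L$ and $\ell(t)\leq C(T-t)^{-1/2}$ for $t<T$, and a family $\cV$ of vector fields, with $L(1+|v|)\leq\ell(t)$ for $v\in\cV_t$, such that the symmetric family $\cA$ given by
\begin{equation}\label{eq:defA}
\begin{aligned}
\cA_t&=\{\pm h(\cdot,v,\chi)+\ell(t)f\ :\ v\in\cV_t,\ \chi\in\cK_t,\ f\in\cB_t\}\quad\text{for }t<T,\\
\cA_T&=\{\pm g(\cdot,\chi)+Lf\ :\ \chi\in\cK_T,\ f\in\cB_T\}
\end{aligned}
\end{equation}
has the following properties.
\begin{enumerate}
\item[(i)] The elements of $\cA_t$ are bounded by $C\ell(t)$, and $\rho_k(\cA_t)\leq C\ell(t)r_k$ for all $k$.
\item[(ii)] If $\alpha_1,\dots,\alpha_k\in\cA$ and $\pi(s)$ is a probability vector which is Borel in $s$, then for all $t<T$,
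\begin{equation}\label{eq:defV}
\int_{(t,T]}\nabla P_{s-t}\Big(\sum_l\pi_l(s)\alpha_l(s,\cdot)\Big)\lambda(ds)\in\overline{\cV_t}.
\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\ell(t)=L(1+B\omega(t))$ for $t<T$, with $B$ and $b$ to be chosen. Given $\cV$, let $\cA[\cV]$ be defined by \eqref{eq:defA}. Given $\cA$, let $\cV[\cA]$ be the family of the integrals \eqref{eq:defV} for which $\pi$ takes rational values and is, on $(0,T)$, a step function with rational jump times. Set $\cV^0=\{0\}$ and $\cV^{i+1}=\cV[\cA[\cV^i]]$. This sequence increases, as $0\in\cV^1$ by symmetry. We show by induction that, for all $t<T$ and all $k$,
\begin{equation}\label{eq:ind}
\sup_{v\in\cV^i_t}\|v\|_\infty\leq B\omega(t),\qquad R_k(\cV^i_t)\leq B\omega(t)r_k.
\end{equation}
Assume this for some $i$ and let $\cA=\cA[\cV^i]$. We apply \eqref{eq:maurer} to the pairs $(v,(1+B\omega(t))\chi)$, of which $h(\cdot,v,\chi)$ is a $2L$-Lipschitz function. With \eqref{eq:KB}, we obtain for $t<T$
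\begin{equation}\label{eq:indA}
\sup_{\alpha\in\cA_t}\|\alpha\|_\infty+\frac{\rho_k(\cA_t)}{r_k}\leq C_0(1+B)\omega(t),
\end{equation}
and the bound $C_0$ for $t=T$, where $C_0$ depends neither on $B$ nor on $b$. We now bring the supremum inside the integral \eqref{eq:defV} and use Lemma \ref{lem:dom}(ii) and \eqref{eq:omega}:
\[
\sup_{v\in\cV^{i+1}_t}\|v\|_\infty+\frac{R_k(\cV^{i+1}_t)}{r_k}\leq C_1\big(1+(1+B)b^{-1/2}\big)\omega(t).
\]
The choice $B=2C_1$, $b=(1+B)^2$ closes the induction. By monotone convergence, $\cV=\bigcup_i\cV^i$ also satisfies \eqref{eq:ind}, so $\cA=\cA[\cV]$ satisfies \eqref{eq:indA}, which gives (i). Finally $\cV[\cA]\subset\cV$, and (ii) follows by approximating $\pi$ almost everywhere by step functions.
\end{proof}

\subsection{Comparing two particle systems}
We steer both systems along the gradient of a smooth version of the norm
\[
z\mapsto\int_{(t,T]}\|P_{s-t}z\|_{\cA_s}\lambda(ds),
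\]
evaluated at the difference of their approximations. This is a form of the extremal shift of Krasovskii and Subbotin \cite{KS}, which Averboukh \cite{Av} adapted to mean field games of two teams. Since the approximations have no martingale part, no second derivative of the norm appears.

\begin{proof}[Proof of Proposition \ref{prop:NM}]
Enumerate $\cA=\{\alpha_1,\alpha_2,\dots\}$. For $k\geq2$, $s\in(0,T]$ and $w\in L^1$, set
\[
S_s(w)=\frac{\ell(s)}k\log\sum_{l\leq k}\exp\Big(\frac k{\ell(s)}\la\alpha_l(s,\cdot),w\ra\Big),
\]
so that
\begin{equation}\label{eq:soft}
\max_{l\leq k}\la\alpha_l(s,\cdot),w\ra\leq S_s(w)\leq\|w\|_{\cA_s}+\ell(s)\frac{\log k}k.
\end{equation}
The derivative $S_s'(w)$ is a convex combination of the $\alpha_l(s,\cdot)$, and it is $Ck\ell(s)$-Lipschitz from $L^1$ to the bounded functions. By Lemma \ref{lem:family},
\[
v(t,w):=\int_{(t,T]}\nabla P_{s-t}\big[S'_s(P_{s-t}w)\big]\lambda(ds)\in\overline{\cV_t},
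\]
and $v(t,\cdot)$ is $Ck(T-t)^{-1/2}$-Lipschitz. Next, let
\[
\mathsf a(\xi,p,v,\mu)=-\big(H(\xi,p,\mu)-H(\xi,v,\mu)\big)\frac{p-v}{|p-v|^2+k^{-2}}.
\]
This vector is bounded by $L$, it is $Ck$-Lipschitz in $v$, and
\begin{equation}\label{eq:aim}
|H(\xi,p,\mu)+\mathsf a\cdot p-H(\xi,v,\mu)-\mathsf a\cdot v|\leq L/k.
\end{equation}

We claim that there are controlled systems $X$ and $X'$, starting from $x$ and $y$, such that, with $z_t=u_t-u'_t$ and $v_t=v(t,z_t)$,
\begin{align*}
a^i_t&=\mathsf a\big(X^i_t,ND_{x_i}V^N(t,X_t),v_t(X^i_t),m_t\big),\\
a'^i_t&=\mathsf a\big(X'^i_t,MD_{x_i}V^M(t,X'_t),v_t(X'^i_t),m'_t\big).
\end{align*}
Indeed, take first $N+M$ independent particles without drift. Inserting these formulas in the definition of $u-u'$ gives, path by path, a Volterra equation for $z$ in $L^1$. On each interval $(0,T']$ with $T'<T$, its kernel is $(t-r)^{-1/2}$ and its nonlinearity is Lipschitz. Picard iteration gives a unique solution on $(0,T)$, which is progressively measurable. The resulting $a,a'$ are bounded by $L$, and Girsanov's theorem provides a probability under which they are the drifts of $X,X'$.

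Let $z_0=m_x-m_y$. For fixed $s$, the curve $t\mapsto P_{s-t}z_t$ is absolutely continuous from $[0,s]$ to $L^1$, and for bounded $f$,
\[
\frac d{dt}\la f,P_{s-t}z_t\ra=\frac1N\sum_ia^i_t\cdot\nabla P_{s-t}f(X^i_t)-\frac1M\sum_ia'^i_t\cdot\nabla P_{s-t}f(X'^i_t).
\]
The chain rule and Fubini's theorem then give
\[
\int_{(0,T]}\big(S_s(z_s)-S_s(P_sz_0)\big)\lambda(ds)=\int_0^T\Big(\frac1N\sum_ia^i_t\cdot v_t(X^i_t)-\frac1M\sum_ia'^i_t\cdot v_t(X'^i_t)\Big)dt.
\]
We subtract the identities \eqref{eq:ito} for $V^N$ and $V^M$, and we use \eqref{eq:aim} and the last equality. This yields
\begin{equation}\label{eq:key}
V^N(0,x)-V^M(0,y)\leq\E\int_{(0,T]}\big(\delta_s-S_s(z_s)+S_s(P_sz_0)\big)\lambda(ds)+\frac Ck,
\end{equation}
where $\delta_s$ stands for $|G(m_T)-G(m'_T)|$ if $s=T$, and otherwise
\[
\delta_s=|\la H(\cdot,v_s,m_s),m_s\ra-\la H(\cdot,v_s,m'_s),m'_s\ra|.
\]
We apply Lemma \ref{lem:freeze} with the constant $\ell(s)$, to $\psi=g$ if $s=T$ and to $\psi(w,j)=h(w,v_s(w),j)$ otherwise. Since $m_s-m'_s=z_s+\zeta_s-\zeta'_s$, $v_s\in\overline{\cV_s}$ and $\chi_s\in\overline{\cK_s}$, the definition \eqref{eq:defA} gives
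\[
\delta_s\leq\|z_s\|_{\cA_s}+\|\zeta_s\|_{\cA_s}+\|\zeta'_s\|_{\cA_s}+\ell(s)Z_s.
\]
By Proposition \ref{prop:zeta} and Lemma \ref{lem:family}(i), the last three terms have expectation at most $C\ell(s)(r_N+r_M)$. From \eqref{eq:soft} and \eqref{eq:key} we deduce
\[
V^N(0,x)-V^M(0,y)\leq C\Big(r_N+r_M+D_T(z_0)+\frac{\log k}k\Big)+\int_{(0,T]}\E\,\phi^k_s(z_s)\,\lambda(ds),
\]
where $\phi^k_s(w)=\|w\|_{\cA_s}-\max_{l\leq k}\la\alpha_l(s,\cdot),w\ra$.

It remains to let $k\to\infty$, keeping in mind that $z$ depends on $k$. Fix $s$. The functions $\phi^k_s$ are continuous on $L^1$ and decrease to $0$, hence they converge uniformly on compact sets. With probability close to one, uniformly in $k$, all the particles stay in a large ball. On this event $z_s$ lies in a fixed compact subset of $L^1$. Indeed, stopping the integrals which define $z_s$ at $s-\eps$ gives an element of a fixed compact set, and changes $z_s$ by at most $C\sqrt\eps$. As $\phi^k_s(z_s)\leq C\ell(s)$, the last integral tends to $0$ by dominated convergence. Exchanging the roles of the two systems ends the proof.
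\end{proof}

\subsection{Passing to the limit}
Assume now that $r_N\to0$. If $\mu_k\to\mu$ weakly, then $P_s\mu_k\to P_s\mu$ in $L^1$ for $s>0$, so $D_\tau(\mu_k-\mu)\to0$. By Proposition \ref{prop:NM}, for $t<T$, the sequence $V^N(t,x^N)$ converges whenever $m_{x^N}\to\mu$, and its limit $U(t,\mu)$ depends only on $(t,\mu)$. This function satisfies \eqref{eq:main} and
\begin{equation}\label{eq:Ulip}
|U(t,\mu)-U(t,\nu)|\leq CD_{T-t}(\mu-\nu).
\end{equation}
We have to show that it is a viscosity solution.

We call \emph{admissible} a continuous curve $(\mu_s)$ in $\cP$ which solves $\partial_s\mu=\Delta\mu-\operatorname{div}(a\mu)$ for some Borel field with $|a|\leq L$. Such a curve satisfies
\begin{equation}\label{eq:adm}
\|\mu_s-P_s\mu_0\|_1\leq C\sqrt s,\qquad E(\mu_\tau)+\frac12\int_0^\tau\cI(\mu_s)\,ds\leq E(\mu_0)+(L+2)^2\tau.
\end{equation}
The first bound is Duhamel's formula. The second is the classical entropy estimate for a bounded drift (see \cite[Section 7.4]{BKRS}), which reads here, since $|\nabla\log\gamma_*|\leq1$,
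\[
\frac d{ds}E(\mu_s)=-\int(\nabla\log\mu_s-a)\cdot(\nabla\log\mu_s-\nabla\log\gamma_*)\,d\mu_s\leq-\cI+(L+1)\sqrt\cI+L.
\]

\begin{Lemma}\label{lem:dpp}
We have $|U(t,\mu)-G(P_{T-t}\mu)|\leq C\sqrt{T-t}$. Moreover, for $t<t+\tau<T$, $\mu\in\cP$ and $\varphi\in C^2_b(\R^d)$, there is a random admissible curve starting from $\mu$ such that
\begin{multline*}
\big|\E\big[U(t+\tau,\mu_\tau)-\la\varphi,\mu_\tau-\mu\ra\big]-U(t,\mu)-\tau\la H(\cdot,\nabla\varphi,\mu)-\Delta\varphi,\mu\ra\big|\\
\leq C(1+\|\varphi\|_{C^2})\int_0^\tau\big(\sqrt s+\|P_s\mu-\mu\|_1\big)ds.
\end{multline*}
\end{Lemma}
\begin{proof}
For any controlled system and any fixed $\nu\in\cP$,
\[
|J(\cdot,m_s)-J(\cdot,\nu)|\leq|K\zeta_s|+\|\zeta_s\|_\cF+2\|u_s-\nu\|_1.
\]
Let $\psi$ be deterministic, bounded by $\ell$ and $\ell$-Lipschitz in $j$. We use \eqref{eq:uL1}, Proposition \ref{prop:K}, and Proposition \ref{prop:zeta} for $\cF$ and for the single function $\psi(\cdot,J(\cdot,\nu))$, to get
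\begin{equation}\label{eq:cons}
\E|\la\psi(\cdot,J(\cdot,m_s)),m_s\ra-\la\psi(\cdot,J(\cdot,\nu)),\nu\ra|\leq C\ell\big(r_N+\sqrt s+\|P_sm_0-\nu\|_1\big).
\end{equation}
Take $x^N$ with $m_{x^N}\to\mu$. Consider the controlled system, given by Girsanov's theorem, whose drift is the feedback $\mathsf a$ above with $p=p^i_s$ and $v=\nabla\varphi(X^i_s)$, without the term $k^{-2}$ (and $\mathsf a=0$ if $p=v$). The left side of \eqref{eq:aim} then vanishes, and \eqref{eq:ito} together with It\^o's formula for $\varphi$ gives, for $t+\tau\leq T$,
\[
\E\big[V^N(t+\tau,X_\tau)-\la\varphi,m_\tau-m_0\ra\big]-V^N(t,x^N)=\E\int_0^\tau\la H(\cdot,\nabla\varphi,m_s)-\Delta\varphi,m_s\ra\,ds.
\]
The first claim follows by taking $\varphi=0$ and $\tau=T-t$, using \eqref{eq:cons} with $\psi=g$ and $\nu=P_\tau\mu$, and letting $N\to\infty$.

For the second, we use \eqref{eq:cons} with $\psi=h(\cdot,\nabla\varphi,\cdot)-\Delta\varphi$ and $\nu=\mu$, and we replace $V^N$ by $U$ thanks to \eqref{eq:main}. As the drifts are bounded, the laws of $(m_s)_{s\leq\tau}$ are tight in $C([0,\tau];\cP)$. The function $U(t+\tau,\cdot)$ is bounded and continuous, so any limit in law $(\mu_s)$ satisfies the required inequality. Finally, for $f\in C_c^\infty([0,\tau]\times\R^d)$, the martingale part of $\la f_s,m_s\ra$ is of order $N^{-1/2}$. Thus, almost surely, for all such $f$,
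\[
\Big|\la f_\tau,\mu_\tau\ra-\la f_0,\mu\ra-\int_0^\tau\la\partial_sf+\Delta f,\mu_s\ra\,ds\Big|\leq L\int_0^\tau\la|\nabla f|,\mu_s\ra\,ds.
\]
By the Hahn-Banach theorem, $(\mu_s)$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:dpp}, $U$ is bounded and satisfies the terminal condition. The same Lemma with $\varphi=0$, together with \eqref{eq:Ulip} and \eqref{eq:adm}, gives
\[
|U(t+\tau,\mu)-U(t,\mu)|\leq C\sqrt\tau+CD_{T-t-\tau}(P_\tau\mu-\mu).
\]
Since $\|P_s(P_\tau\mu-\mu)\|_1\leq C\min(1,\tau/s)$, the function $U$ is continuous on $[0,T)\times\cP$.

Let $(t,\mu)$ be a point of local maximum of $U-\Phi-\kappa E$. Then $E(\mu)<\infty$, so $\mu$ has a density and $\|P_s\mu-\mu\|_1\to0$. Hence $\|\mu_s-\mu\|_1\to0$ as $s\to0$, uniformly over the admissible curves starting from $\mu$. These curves also satisfy $|\la f,\mu_\tau-\mu\ra|\leq C\tau\|f\|_{C^2}$. With $\varphi=\varphi(t,\mu)$ the derivative of $\Phi$, we thus have, uniformly,
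\[
\Phi(t+\tau,\mu_\tau)-\Phi(t,\mu)=\tau\partial_t\Phi(t,\mu)+\la\varphi,\mu_\tau-\mu\ra+o(\tau).
\]
For the curve of Lemma \ref{lem:dpp}, the maximality of $(t,\mu)$ and \eqref{eq:adm} yield
\[
\tau\mathcal H[\Phi](t,\mu)+o(\tau)\leq\kappa\,\E[E(\mu_\tau)-E(\mu)]\leq\kappa(L+2)^2\tau-\frac\kappa2\E\int_0^\tau\cI(\mu_s)\,ds.
\]
We divide by $\tau$ and let $\tau\to0$. By lower semi-continuity, $\cI(\mu)<\infty$ and the inequality of Definition \ref{def:visc} holds with $c_0=(L+2)^2$. Lemma \ref{lem:dpp} is two-sided, so the super-solution property is obtained in the same way. Uniqueness is Theorem \ref{thm:comp}.

We turn to the lower bound. If $h=0$, the function $U(t,\mu)=G(P_{T-t}\mu)$ is continuous and satisfies Lemma \ref{lem:dpp} with $\mu_s=P_s\mu$. It is therefore the solution, whatever $\cF$ is. We use only the first component of $J$ and take $g(x,j)=\min(|j|,1)$. Choose $(\tau,x)$ realizing at least half of the supremum which defines $\rho_N(\cF)$. With $K=0$ and $F(\mu)=\frac12\|\mu-P_\tau m_x\|_\cF$, the error at $(T-\tau,x)$ is at least $\rho_N(\cF)/4$. With $F=0$ and $K(x,y)=\operatorname{sign}(y_1)$, the error at $x=0$ is the expected modulus of the mean of $N$ independent signs, which is at least $(2N)^{-1/2}$. One of these two numbers is at least $r_N/8$.
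\end{proof}

\subsection{Quadratic Hamiltonians}
When the terminal condition is Lipschitz for $W_1$, the rate extends to Hamiltonians with quadratic growth, still measurable and non convex. Let $\pi_R$ be the projection on the ball of radius $R$, and let $H_R(x,p,\mu)=H(x,\pi_Rp,\mu)$.

\begin{Cor}\label{cor:quad}
In \eqref{hyp}, replace the Lipschitz condition on $h$ by
\[
|h(x,p,j)-h(x,p',j')|\leq L(1+|p|+|p'|)|p-p'|+L|j-j'|,
\]
and assume in addition that $G$ is $L$-Lipschitz for $W_1$ and that $\rho_N(\cF)\to0$. There is $\Lambda=\Lambda(L,T)$ such that \eqref{hjN} has a solution with $N|D_{x_i}V^N|\leq\Lambda$, unique among mild solutions with bounded gradient. It satisfies \eqref{eq:main}, where $U$ is the viscosity solution of \eqref{hj} for $H_R$, for any $R\geq\Lambda$.
\end{Cor}
\begin{proof}
By Theorem \ref{thm:main}, it suffices to bound $N|D_{x_1}V|$ independently of $N$ and $R$, where $V$ solves \eqref{hjN} for $H_R$. We use the method of Ishii and Lions \cite{IL}. Let $\mathbf H(x,p)=\sum_iH_R(x_i,p_i,m_x)$. If $x=(x_1,x')$ and $y=(y_1,x')$, then $\|m_x-m_y\|_1\leq2/N$, so that, with $r=|x_1-y_1|$ and $C_0=C_0(L)$,
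\[
|\mathbf H(x,p)-\mathbf H(y,p)|\leq C_0(1+|p_1|^2),\qquad N|G(m_x)-G(m_y)|\leq L\min(r,6).
\]
These bounds survive a mollification in $x$ of $\mathbf H$ and of $G(m_x)$. The corresponding solutions converge to $V$, because the difference solves a linear equation with bounded drift, whose source is dominated by a multiple of $(T-t)^{-1/2}$ and tends to $0$ almost everywhere. We may thus assume that $V$ is a classical solution.

Let $w=N(V(t,x_1,x')-V(t,y_1,x'))$. For every $\xi\in\R^d$,
\[
-\partial_tw-\Delta w\leq C_0(1+|\xi|^2)+C_{R,N}\big(|D_{x_1}w-\xi|+|D_{y_1}w+\xi|+|D_{x'}w|\big).
\]
With $\xi=0$, the maximum principle gives $w\leq C_1:=6L+C_0T$. Let $e=(x_1-y_1)/r$. As $D^2_{x_1y_1}w=0$, we may replace $\Delta$ by the degenerate elliptic operator $\Delta+2\operatorname{tr}[(I-2e\otimes e)D^2_{x_1y_1}]$, which maps a function $\psi(r)$ to $4\psi''(r)$. Take $\psi(r)=2C_0^{-1}\log(1+\sigma r)$ and define $r_0$ by $\psi(r_0)=C_1$. For $\sigma$ large, depending only on $L$ and $T$, we have $\psi'\geq L\geq1$ on $[0,r_0]$. On this interval, $\psi(r)\geq Lr$ and $-4\psi''=2C_0\psi'^2\geq C_0(1+\psi'^2)$. With $\xi=\psi'(r)e$, the maximum principle on $\{0<r<r_0\}$ gives $w\leq\psi(r)$. Hence $N|D_{x_1}V|\leq\Lambda:=\psi'(0)$.
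\end{proof}

With Remark \ref{rem:ex}(3), this contains the upper bound of \cite{Munoz} for $d\geq2$ without common noise, and shows that it requires neither the convexity nor the continuity in $x$ of the Hamiltonian.

\end{document}
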